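# Blow-up of classical solutions to 3D compressible magnetohydrodynamic equations with large initial data, for every $\gamma>1+2/\sqrt3$ other than 3

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the viscous, resistive, isentropic magnetohydrodynamic equations in $\mathbb R^3$, which include the compressible Navier–Stokes equations. The known implosions of smooth solutions require $\gamma<1+2/\sqrt3$, so that viscosity is negligible at the singularity. We treat the range $\gamma>1+2/\sqrt3$. There, the Navier–Stokes equations have a smooth, radial, exactly self-similar blow-up solution, with positive density decaying at infinity, if and only if $\gamma\ne3$. For each such $\gamma$ and each smooth compactly supported initial magnetic field, we deduce blow-up from smooth data of finite energy, with or without vacuum at infinity. The proof uses no computer assistance.

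**Contents.** 1. Introduction. 2. Preliminaries. 3. Time-independent profiles. 4. Proof of Theorem 1.1.

## 1. Introduction

An isentropic conducting fluid in $\mathbb R^3$ with density $\rho$, velocity $u$ and magnetic field $H$ obeys

$$
\begin{cases}
\rho_t+\operatorname{div}(\rho u)=0,\\
(\rho u)_t+\operatorname{div}(\rho u\otimes u)+\nabla\rho^\gamma=(\nabla\times H)\times H+\mu\Delta u+(\mu+\lambda)\nabla\operatorname{div}u,\\
H_t-\nabla\times(u\times H)=\nu\Delta H,\qquad \operatorname{div}H=0.
\end{cases}\tag{1.1}
$$

We prescribe

$$
(\rho,u,H)|_{t=0}=(\rho_0,u_0,H_0),\qquad (\rho,u,H)\to(\tilde\rho,0,0)\ \text{ as }|x|\to\infty .\tag{1.2}
$$

The constants satisfy $\gamma>1$, $\mu>0$, $3\lambda+2\mu\ge0$, $\nu>0$ and $\tilde\rho\ge0$. For $H=0$ this is the compressible Navier–Stokes system.

Strong solutions exist locally [20, 7], and weak solutions exist globally for $\gamma>3/2$ in bounded domains [11]. Huang–Li–Xin [12] (for $H=0$) and Li–Xu–Zhang [16] obtained global classical solutions with vacuum and small energy. Hong–Hou–Peng–Zhu [10] allowed large energy when $\gamma$ is near 1 and $\|H_0\|_{L^2}$ is small. The question behind these works is whether classical solutions are global without any smallness, at least for some range of $\gamma$.

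Put $\gamma_*=1+2/\sqrt3$. Merle–Raphaël–Rodnianski–Szeftel [17] gave a negative answer for $H=0$ and all but countably many $\gamma<\gamma_*$, with one nondegeneracy condition checked numerically. The values $7/5$ and $5/3$ were treated in [2] and [19], and non-radial data in [3]. See [4] for degenerate viscosity and [9] for heat-conducting flow. All these solutions are perturbations of imploding Euler flows. For (1.1), such flows dominate viscosity only if $\gamma<\gamma_*$. The earlier breakdown theorem of Xin [22] concerns compactly supported densities.

To pass $\gamma_*$ we look for solutions invariant under the scaling of the viscous equations, as Leray proposed for incompressible flow. In the incompressible case there is no nontrivial profile in $L^3$ [18]. For heat-conducting compressible flow, nonexistence under a smallness condition is proved in [8].

**Notations.**

(i) $\alpha=1/\gamma$, $\beta=(\gamma+1)/(2\gamma)$, $b=1+\beta$, and $\tau=T-t$.

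(ii) $\langle y\rangle=(1+|y|^2)^{1/2}$. The letters $c,C$ denote positive constants, and $f\asymp g$ means $cg\le f\le Cg$.

(iii) A *profile* is a smooth radial pair $(\varrho,U)$ on $\mathbb R^3$, with $\varrho>0$, such that (1.1) is solved by

$$
\rho_s=\tau^{-\alpha}\varrho(x/\tau^\beta),\qquad u_s=\tau^{\beta-1}U(x/\tau^\beta),\qquad H=0 .\tag{1.3}
$$

Our main results are the following.

**Theorem 1.1.** *Let $\gamma>\gamma_*$, $\gamma\ne3$ and $\tilde\rho\ge0$. Let $H_0\in C_c^\infty(\mathbb R^3)$ be divergence free. For every sufficiently small $T>0$ there are smooth data $\rho_0>0$ and $u_0$ with the following properties.*

*Outside a ball, $u_0=0$, and $\rho_0$ equals $\tilde\rho$ if $\tilde\rho>0$ and a multiple of $|x|^{-2}$ if $\tilde\rho=0$. The solution of (1.1)–(1.2) is smooth on $\mathbb R^3\times[0,T)$. For a profile $(\varrho,U)$,*

$$
\tau^{\alpha}\rho(\tau^\beta y,t)\to\varrho(y),\qquad \tau^{1-\beta}u(\tau^\beta y,t)\to U(y)\qquad\text{as }t\to T,\tag{1.4}
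$$

*locally uniformly in $y$. Moreover $\|\rho(t)\|_{L^\infty}\asymp(T-t)^{-1/\gamma}$ and $\|H(t)\|_{L^\infty}\le2\|H_0\|_{L^\infty}$.*

**Theorem 1.2.** *Let $\gamma>\gamma_*$. A profile with $\varrho\to0$ at infinity exists if and only if $\gamma\ne3$. It can be chosen so that $(\beta y+U)\cdot y\ge c|y|^2$ and, for all $j\ge0$,*

$$
\varrho\asymp\langle y\rangle^{-\alpha/\beta},\qquad |\nabla^j\varrho|\le C_j\langle y\rangle^{-\alpha/\beta-j},\qquad|\nabla^jU|\le C_j\langle y\rangle^{1-1/\beta-j}.\tag{1.5}
$$

**Remark 1.1.** Together with [17], Theorem 1.1 gives blow-up for all but countably many $\gamma>1$. Thus there is no interval of adiabatic exponents on which all large smooth data have global classical solutions.

**Remark 1.2.** For $\tilde\rho=0$ our data have finite energy and satisfy the regularity and compatibility conditions of [10, 16]. The magnetic field may be zero or arbitrarily large. It does not drive the singularity.

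**Remark 1.3.** We do not decide whether blow-up occurs for $\gamma=\gamma_*$ or $\gamma=3$. We do not claim that the blow-up is stable.

We now comment on the proof. The profile equations form a system of ODEs, and we shoot with the central pressure $p$. Far from the origin the Reynolds number is large, and orbits follow self-similar Euler flows with shocks. For large $p$ the orbit stays subsonic. If some other orbit escapes to large velocities, we find a profile at the boundary of the escaping set. A counting argument is needed there to exclude infinitely many shocks.

The main difficulty is to find one escaping orbit. As $p\to0$, orbits approach an inviscid collapsing cavity of the type studied by Hunter [13] and Lazarus [15]. For $\gamma\ge6$ a barrier shows that they escape. For $\gamma<6$ the cavity flow can enter a sonic point which is a folded node in the sense of [21], and viscous orbits might pass through it. We show that passing through forces uniform smoothness, as in the resonance phenomenon of [1]. On the other hand, the viscous layer at the cavity wall creates a term of size $(\epsilon|\log\epsilon|)^{2-\alpha}$, where $\epsilon$ is the inverse Reynolds number. These two facts are incompatible. When the eigenvalue ratio at the node is an integer we also need an obstruction involving Hermite polynomials, which is closely related to the Melnikov computations in [21, 14].

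The passage to finite energy follows the scheme of [17, 2]: energy estimates, finitely many unstable modes, and Brouwer's theorem. As in [5], the weight is adapted to the outgoing flow.

The paper is organized as follows. Section 2 collects elementary facts and derives the profile equations. Section 3 proves Theorem 1.2, and Section 4 proves Theorem 1.1.

## 2. Preliminaries

From now on $\gamma>\gamma_*$, that is, $1/2<\beta<\sqrt3-1$. After dilating $x$ and $t$ by a common factor we may assume $2\mu+\lambda=1$.

We shall use the Landau–Kolmogorov inequality on $[-1,1]$,

$$
\|f^{(i)}\|_\infty\le C_j\|f\|_\infty^{1-i/j}\big(\|f\|_\infty+\|f^{(j)}\|_\infty\big)^{i/j},\qquad 0\le i\le j,\tag{2.1}
$$

and the following fact.

**Lemma 2.1.** *Let $f_n'=\Lambda_n(a_nf_n+h_n)$ on an open interval, with continuous coefficients, $\Lambda_n>0$, $|a_n|\ge c$ and $|h_n|\le C$. If the integrals of $f_n$ over each compact subinterval are bounded, then $(f_n)$ is locally uniformly bounded.*

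*Proof.* By the mean value theorem, $f_n$ is bounded at some point on each side of a given compact subinterval. Where $|f_n|>C/c$, the derivative of $|f_n|$ has the sign of $a_n$. ∎

Write $r=|y|$ and $U=(z(r)-\beta)y$. The mass equation for (1.3) reads $(r^3\varrho z)_r=b\varrho r^2$. Hence $z>0$ and $z(0)=z_0:=b/3$. Put

$$
F=\operatorname{div}U+\alpha,\qquad M=\varrho zr^2,\qquad P=\varrho^\gamma,\qquad \chi=\frac{\gamma P}{Mz},\qquad {}'=\frac d{d\xi}=zr\frac d{dr}.
$$

Here $M$ is the Reynolds number and $\chi^{-1/2}$ the Mach number of the flow $\beta y+U$. We refer to $\xi$ as time. The profile equations are

$$
z'=z(F+b-3z),\quad M'=(b-z)M,\quad P'=-\gamma FP,\quad F'=M\big[(1-\chi)zF+S(z)\big],\tag{2.2}
$$

where

$$
S(z)=-2(z-z_-)(z-z_+),\qquad \{z_-,z_+\}=\{\beta/2,\,1-\beta\},\quad z_-\le z_+ .
$$

The two roots coincide exactly when $\gamma=3$. Define

$$
\zeta=z\chi^{\frac1{\gamma+1}},\quad K=P+Mz-F,\quad k=\frac KM,\quad \Gamma=2\beta\zeta-k,\quad \phi(z,\zeta)=z+\frac{\zeta^{\gamma+1}}{\gamma z^\gamma},
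$$

$$
\sigma=\frac{3\gamma-1}{\gamma+1},\quad z_*=\frac{(\gamma-1)b}{3\gamma-1},\quad k_0=\frac{\beta(1-\beta)}b,\quad g(z)=bk_0+3\beta z-2z^2 .
$$

The function $\phi(\cdot,\zeta)$ is convex, with minimum $2\beta\zeta$ at $z=\zeta$. Direct computation from (2.2) gives

$$
F=M(\phi-k),\qquad K'=Mg(z),\qquad\zeta'=\sigma(z_*-z)\zeta,\tag{2.3}
$$

$$
(F-P)'=M\big[z'+(z-\beta)(z+1-\beta)\big],\qquad (K-\beta M)'=-2M(z-\beta)^2,\tag{2.4}
$$

$$
(\log\chi)'=-\Lambda,\qquad \Lambda:=(\gamma+1)F+2b-4z,\tag{2.5}
$$

$$
\Gamma'=S(\zeta)-3\beta(z-\zeta)+2(z-\zeta)^2-(b-z)\Gamma .\tag{2.6}
$$

We also have

$$
\tfrac14<z_-\le z_+<z_*<z_0<\beta,\qquad z_+<\tfrac12,\qquad S(z)\le z/10\ \text{ for }z>0.
$$

The inequality $z_+<z_*$ is equivalent to $\gamma>\gamma_*$.

At a point where $F'=0$ one has $F''=Mz\,q(z,F)$, with

$$
q(z,F)=(F+S_z)(F+b-3z)+(F+S/z)(\gamma F+b-z).
$$

At the roots of $S$,

$$
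(\gamma+1)\,q(z_\pm,F)=\Lambda^2-3\beta\Lambda+(3\gamma-1)S_z(z_\pm)(z_*-z_\pm).\tag{2.7}
$$

At $z_-$, the discriminant of this quadratic is $33\beta^2-40\beta+16$ if $\gamma<3$, and $(-6\gamma^3+39\gamma^2-16\gamma+3)/(4\gamma^2)$ if $\gamma>3$. So for $\gamma<6$, $\gamma\ne3$, it has two distinct positive roots. We write them as $(\gamma+1)\kappa_1<(\gamma+1)\kappa_2$.

**Lemma 2.2.** *For each $p\ge0$, (2.2) has a unique solution for which $(z,F,P)$ is analytic in $M$ near $M=0$, with value $(z_0,0,p)$ there. It depends analytically on $p$. It continues for all time, or until $z$ first reaches 1. In the second case we say that the orbit **exits**, and then $z'>0$ at the exit. Up to the exit,*

$$
M'\ge M/2,\qquad p-4M\le K\le p+\beta M .\tag{2.8}
$$

*Proof.* With $M$ as independent variable, (2.2) has the form $M\,dY/dM=f(M,Y)$. The eigenvalues of $\partial_Yf$ at the initial point are nonpositive. The Briot–Bouquet theorem gives a unique analytic solution, analytic in parameters, whenever no eigenvalue is a positive integer. Since $S(z_0)<0$, both $F$ and $z'$ are negative for small $M$. The bounds (2.8) follow from (2.2) and (2.4). They give $P'\le\gamma|K|P$, so the solution continues.

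Suppose $z'=0$ at the exit. There $F=2-\beta$ and $F'\le0$, whence $\chi\ge1-\beta>1/4$. Consider the last interval on which $F>0$. It starts at a point where $S\ge0$, so $z\le z_+$ there. On this interval $z$ increases while $z\le z_0$. By (2.5), $\chi z^2$ decreases on it, and $\chi z^3$ decreases once $z\ge0.35>b/5$. Thus $\chi\ge2$ where $z\le1/2$, and $\chi\ge1$ where $z\le0.62$. The equation for $F$ then gives $F\le1/10$ while $z\le0.62$. But then $z'<0$ at $z=0.62$, a contradiction. ∎

For $p>0$, the function $r^2=M/(P^\alpha z)$ is an analytic coordinate near $M=0$. So each orbit defines a pair $(\varrho,U)$ which is smooth at the origin. Orbits are always stopped at their exit, and different orbits are compared at equal *levels* $M$.

## 3. Time-independent profiles

Until the last paragraph of this section we assume $\gamma\ne3$. Let $\mathcal A$ be the set of $p>0$ whose orbit exits. By Lemma 2.2, $\mathcal A$ is open and the exit level is continuous on it. The key statement is the following.

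**Proposition 3.1.** *The set $\mathcal A$ is bounded and nonempty. If $p^*$ is the right endpoint of a component of $\mathcal A$, then the orbit of $p^*$ defines a profile satisfying $z\ge c$ and (1.5).*

*Proof.* This follows from Lemmas 3.1–3.9 below. ∎

**Lemma 3.1.** *For $0<\eta<z_*-z_+$ there is $M_\eta$ such that an orbit never exits if, at some time,*

$$
M>M_\eta,\qquad\zeta>z_++\eta,\qquad\chi>1+\eta,\qquad F<1/\eta,\qquad z<0.9 .
$$

*We call such an orbit **trapped**. The orbits of all large $p$ are trapped, and no orbit with $p\in\overline{\mathcal A}$ is trapped.*

*Proof.* As long as $\chi\ge1$, $\zeta$ can decrease only when $\zeta\ge z>z_*$. So $\zeta>z_++\eta$ persists. Choose $\eta'<\eta$ so that $S(z)\le-3\eta'$ in the strip $1\le\chi\le1+\eta'$.

In the strip, $F'\le-\eta'M$ whenever $F\ge-2$. Above the strip, $F'<0$ whenever $F\ge1/\eta'$. Hence $F\le1/\eta'$ throughout. After entering the strip, the orbit either leaves it or has $F\le-2$ within time $C/M$. In the latter case $\chi$ then increases, by (2.5). So $\chi\ge1+\eta'-C/M>1$ always.

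Where $z\ge0.9$, we have $F'\le-cM$ if $F\ge0$, and $z'<0$ if $F\le0$. So $z\le0.9+C/M<1$.

Now let $p$ be large and $M\le2M_\eta$. Since $F'=-(\gamma P-Mz)F+MS$, a continuity argument gives $|F|+|z-z_0|+|\log(P/p)|\le CM/p$. The orbit is therefore trapped. Finally, being trapped is an open condition on $p$. ∎

We next describe orbits at large Reynolds number. Take bounded parameters $p_n>0$ and points on their orbits with $M\to\infty$. Translate these points to $\xi=0$. Along a subsequence the exit times tend to some $e\in[0,\infty]$, and we shall see that $(k_n,\zeta_n)$ converges locally uniformly. We call the result $(k,\zeta)$, defined for $\xi\le e$, a **limit**.

**Lemma 3.2.** *Every limit has the following properties.*

*(a) $k_0\le k\le\beta$ and $\Gamma\le0$. Either $\zeta>0$ or $\zeta\equiv0$. Let $z^\flat\le z^\sharp$ be the roots of $\phi(z,\zeta)=k$, with $z^\flat=0$ and $z^\sharp=k$ if $\zeta\equiv0$. The distance from $z_n$ to $[z^\flat,z^\sharp]$ tends to 0 locally uniformly for $\xi<e$.*

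*(b) Each component of $\{\xi<e:\Gamma<0\}$ consists of a **supersonic arc**, where $z_n\to z^\sharp$, followed by a **subsonic arc**, where $z_n\to z^\flat$. Either may be empty. A subsonic arc can end only at a zero of $\Gamma$. On arcs with $z>0$, all derivatives converge locally uniformly, and*

$$
F=\frac{S(z)}{z(\chi-1)},\qquad(\chi-1)F'=q(z,F).\tag{3.1}
$$

*(c) Near a zero of $\Gamma$, $|\Gamma'-S(\zeta)|\le C|\Gamma|^{1/2}$. Every zero has $S(\zeta)\ge0$. A zero with $\xi<e$ has $\zeta=z_\pm$ and is isolated.*

*(d) If a supersonic arc has $z\le z_*$ and $\zeta\le z_+$ at a point, or at its right end, then it starts at a zero of $\Gamma$ with $\zeta=z_-$. Moreover $\zeta$ increases up to that point.*

*Proof.* (a) By (2.3) and (2.8), $k_n$ is locally bounded, and $k_n$ and $\log\zeta_n$ are locally uniformly Lipschitz. Any limit of $k_n$ satisfies $-4\le k\le\beta$. The remaining variable obeys

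$$
z'=z\big[M(\phi(z,\zeta)-k)+b-3z\big].\tag{3.2}
$$

If $z_n\ge\beta+\eta$, the orbit exits within time $o(1)$. So, on compact subsets of $\{\xi<e\}$, $g(z_n)\ge bk_0$ for large $n$, and $K_n-k_0M_n$ is nondecreasing. Integrating from the distant past gives $k\ge k_0$.

If $\Gamma_n\ge\eta$ at some time, then $(z_n^\gamma)'\ge cM_n$ on a preceding interval of fixed length, which is impossible. Hence $\zeta_n$ is locally bounded and $\Gamma\le0$.

By (3.2), an orbit above $z^\sharp+\eta$ exits within time $o(1)$. An orbit below $z^\flat-\eta$ rises above this value within time $o(1)$ and stays above it.

(b) Let $\Gamma<0$. By (3.2), an orbit below $z^\sharp-\eta$ enters any given neighborhood of $z^\flat$ within time $o(1)$. It stays there while $\Gamma$ remains negative and bounded away from 0. This gives the two arcs, after passing to a subsequence.

On an arc with $z>0$, $|1-\chi|$ is locally bounded below, and $\int F_n$ is bounded by the equation for $z$. Apply Lemma 2.1 to the last equation of (2.2), and then to its successive derivatives. This bounds all derivatives of $F_n$ and gives the first identity in (3.1). Differentiating it gives the second.

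(c) The inequality follows from (a) and (2.6). So $\Gamma$ has derivative $S(\zeta)$ at a zero, from the left if $\xi=e$. Now use $\Gamma\le0$ and $z_\pm<z_*$.

(d) On a supersonic arc, (3.1) gives $z'>0$ for $z_+\le z\le z_*$. Going backward, $z$ therefore stays below $z_*$ and away from it, and $\zeta$ decreases. If the arc extended to $-\infty$, we would have $\zeta\to0$ and $z-k\to0$ there. Then $k'=(\beta-k)(k+1-\beta)+o(1)\ge c$, contradicting (a). So the arc starts at a zero of $\Gamma$ with $\zeta<z_+$, and (c) applies. ∎

In the variables $z$ and $X=\chi z$, subsonic arcs solve

$$
z'=z(F+b-3z),\qquad X'=-X(\gamma F+b-z),\qquad F=\frac{S(z)}{X-z},\qquad X>z,\tag{3.3}
$$

and $k=z+X/\gamma$. The point $(0,\gamma k_0)$ is a saddle of (3.3), with eigenvalues $b(1-\alpha)$ and $-b$. We call its unstable manifold in $\{z>0\}$ the **cavity arc**.

**Lemma 3.3.** *(a) The cavity arc ends in finite time, at a point where $\Gamma=0$ and $\zeta<z_+$.*

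*(b) If $\gamma\ge6$, no limit has a zero of $\Gamma$ with $\zeta=z_-$.*

*Proof.* Let $z_1,z_2$ be the roots of $S$ in either order. Put $c_1=2\gamma z_2/b$ and $\Omega=X-z-c_1(z_1-z)$. The segment $\Omega=0$ joins the saddle to $(z_1,z_1)$. On it, $F=F_1:=2(z-z_2)/c_1$ and $\Omega'=z\,\ell(z)$, where

$$
\ell=-(b/z_2-1)X+(c_1-1)(F_1+b-3z)
$$

is affine in $z$. Near the saddle, $\Omega'=-b\Omega+\ell(0)z$ to first order. So on the cavity arc $\Omega$ initially has the sign of $\ell(0)$. Note also that the expression for $\Omega'$ given by (3.3) is decreasing in $F$ when $X\ge z$.

(a) Take $z_1=1-\beta$. Then

$$
\ell(0)=(1-\beta)\Big(1-2b-\frac\gamma b\Big)<0,\qquad \ell(z_1)=-\frac{(1-\beta)(2+\beta)}\beta+(c_1-1)\Big(\frac{2-3\beta}{c_1}+2\alpha\Big).
$$

If $\gamma>3$, the first term of $\ell(z_1)$ is at most $-4/3$ and the second is at most $2-3\beta+2\beta/b\le1.3$. If $\gamma<3$, the first is at most $-1$ and the second is at most $0.2$. So $\ell<0$, and $\Omega<0$ on the cavity arc.

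Hence the arc is bounded and $z<1-\beta<z_*$ on it. Since $\zeta$ grows exponentially, the arc ends in finite time on the line $X=z$, with $\zeta\le1-\beta$. This proves (a) for $\gamma<3$. For $\gamma>3$, we have $F>F_1$ near $(z_+,z_+)$ in the region $\Omega<0$. Thus $\Omega'<0$ there, and the arc cannot end at that point.

(b) Take $z_1=\beta/2=z_-$. Now $\alpha\le1/6$, $\beta\le7/12$, $k_0>0.15$ and $c_1>3$. Therefore

$$
\alpha\,\ell(0)=k_0-\beta+(1-\alpha)^2-\alpha(1-\alpha)b>0,
$$

$$
\ell(z_1)=-\frac{\beta^2}{1-\beta}+(c_1-1)\Big(1-\frac\beta2-\frac{2-3\beta}{c_1}\Big)>0 .
$$

By Lemma 3.2(d), a zero with $\zeta=z_-$ is preceded by a subsonic arc, on which $z<\zeta<z_-$. There are two cases.

If this arc extends to $-\infty$, then $z\to0$ and $k'=b(k_0-k)+o(1)$ there. As $k$ is bounded, $k\to k_0$, and it is the cavity arc.

Otherwise it follows a supersonic arc. At the junction $k>z^\sharp>z_*$, by Lemma 3.2(d). On the other hand, $\Omega\le0$ would imply $k\le\max\{k_0,\beta^2\}<z_*$.

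In both cases $\Omega>0$ initially, and hence along the arc. Near its end $F\le0$, so $\Omega'/z\ge c_1(1-\beta/2)-2-o(1)>0$. Thus $\Omega$ cannot tend to 0. ∎

Put $\vartheta=\zeta^{1+\alpha}=X^\alpha z$. On the cavity arc, $z,X,k,F$ are functions $z_c,X_c,k_c,F_c$ of $\vartheta$, analytic also at $\vartheta=0$.

**Lemma 3.4.** *Fix a value $\vartheta_1$ taken on the cavity arc before its end. For small $p$, the orbit reaches $\vartheta=\vartheta_1$ at a level $M=1/\epsilon$, with $\epsilon\asymp p^{1/(\gamma-1)}$. At that point*

$$
F=F_c+O(\epsilon),\qquad z=z_c+A_1\epsilon+\epsilon\Delta,\qquad|\Delta|\asymp\epsilon^{1-\alpha}|\log\epsilon|^{2-\alpha},\tag{3.4}
$$

*where $A_1$ does not depend on $p$.*

*Proof.* **Step 1: the orbit of $p=0$.** We mark it by a superscript 0. It has $P=0$. By (2.4), $z'$ stays negative and $F'\le-cM$. With (2.8) this gives $-\beta M\le F^0\le-cM$. Hence $ce^{-CM}\le z^0\le Ce^{-cM}$ for $M\ge1$.

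Let $D=K-Mk_c(\vartheta)$. By (2.3), $dD/dM=G(z,\vartheta)$ for an analytic function $G$ with

$$
G(z_c(\vartheta),\vartheta)=0,\qquad G(z,0)=\frac{g(z)}{b-z}-k_0,\qquad G_0:=G_z(0,0)>0 .
$$

In particular $D^0=K^0-k_0M$ tends to a constant $D_\infty$, exponentially in $M$.

**Step 2: the range $1\le M\le L^2$, where $L=\log(1/p)$.** We work under the bootstrap assumption $|z-z^0|\le p^{\alpha/2}$. Put $h(M)=p+\int_1^M|z-z^0|\,dM$. By (2.3),

$$
|K-K^0|\le Ch,\qquad \frac{d\log\vartheta}{d\log M}=1-\alpha+O(z),\qquad z_c\asymp\vartheta\asymp p^\alpha M^{1-\alpha}.
$$

Equation (3.2) can be written as

$$
\frac{d(z^\gamma)}{dM}=-Az^\gamma+\frac{\vartheta^\gamma}{b-z},\qquad A=\frac{\gamma(K-Mz-b+3z)}{(b-z)M}=\frac{\gamma k_0}b+O(M^{-1}).
$$

Moreover $\int_1^M|A-A^0|\le CMh$. In Duhamel's formula the homogeneous part is therefore $(z^0)^\gamma(1+O(Mh))$. The forced part is $\frac{\vartheta^\gamma}{\gamma k_0}(1+O(1/M))=z_c^\gamma(1+O(1/M))$. Thus

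$$
z=\big((z^0)^\gamma+z_c^\gamma\big)^\alpha+O\big(Mhz^0+z_c/M\big).\tag{3.5}
$$

Gronwall's inequality gives $h\le Cp^\alpha M^2$ and $|z-z^0|\le Cp^\alpha M$, which closes the bootstrap.

Next,

$$
G(z,\vartheta)-G(z^0,0)=G_0(z-z^0-z_c)+O\big(p^\alpha M(z^0+p^\alpha M)\big).
$$

For positive $x_1,x_2$ we have $x_1+x_2-(x_1^\gamma+x_2^\gamma)^\alpha\asymp\min\{x_1,x_2\}$. By Step 1,

$$
\int_1^{L^2}\min\{z^0,z_c\}\,dM\asymp p^\alpha L^{2-\alpha}.
$$

All error terms, including $D-D^0$ at $M=1$, contribute $O(p^\alpha L^{2-2\alpha})$. Hence

$$
D(L^2)=D_\infty-\Delta_0,\qquad\Delta_0\asymp p^\alpha L^{2-\alpha}.\tag{3.6}
$$

**Step 3: the range $M\ge L^2/2$, $\vartheta\le\vartheta_1$.** At its start, (3.5) gives $X=X_c+O(1/M)$ and $F=O(1)$. We have

$$
F+D=M\big[\vartheta X^{-\alpha}+\alpha X-\vartheta X_c^{-\alpha}-\alpha X_c\big].
$$

So, as long as $F$ and $D$ are bounded,

$$
X-X_c=\frac{\gamma X_c}{X_c-z_c}\,\frac{F+D}M+O(M^{-2}).\tag{3.7}
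$$

Then $F'=-M(X_c-z_c)(F-F_c)+O(1)$, and $F=F_c+O(1/M)$ for $M\ge L^2$. Inserting $z=\vartheta X^{-\alpha}$ into $G$ gives

$$
\frac{dD}{d\vartheta}=A_2(\vartheta)(D+F_c)+O(1/M),
$$

with $A_2$ analytic on $[0,\vartheta_1]$. This equation is linear up to a small error, so $F$ and $D$ do stay bounded.

We still have $\vartheta\asymp p^\alpha M^{1-\alpha}$. Therefore $\int d\vartheta/M=O(p^\alpha)$ and $\vartheta(L^2)=o(\Delta_0)$. By (3.6), $D(\vartheta_1)$ differs from a constant by a quantity comparable to $\Delta_0$. Since $p^\alpha\asymp\epsilon^{1-\alpha}$, (3.7) gives (3.4). ∎

**Suppose now that $\mathcal A=\emptyset$.** Let $p\to0$ along a sequence. By Lemma 3.4 we obtain a limit with $e=\infty$ which begins with the cavity arc. By Lemmas 3.2(c) and 3.3, this arc ends at $\zeta=z_-$, and $\gamma<6$. It is followed by a supersonic arc, since (2.6) gives $\Gamma'>0$ on subsonic arcs with $z_-<\zeta<z_+$.

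Near the junction we use the variables

$$
s=\log(\zeta/z_-),\qquad\delta=\sigma\big(z_*\log(z/\zeta)-z+\zeta\big),\qquad m=1/M,
$$

and write a dot for $d/ds$. Then $\delta$ is a positive analytic multiple of $z-\zeta$, and $F=\dot\delta+\sigma(z_*-\zeta)-b+3z$. System (2.2) becomes

$$
m(\ddot\delta+B_1\dot\delta+B_0)=a\,(\delta\dot\delta-B),\qquad\dot m=-Em .\tag{3.8}
$$

Here $a,B,B_0,B_1,E$ are analytic functions of $(s,\delta)$, with $a(0,0)>0$ and

$$
B=(\kappa_1+\kappa_2)\delta-\kappa_1\kappa_2s+O(s^2+\delta^2).
$$

The cavity arc $\delta_c$ solves $\delta_c\dot\delta_c=B$ for $s<0$. It is an orbit of the planar field $(\delta,B)$, which has a node with distinct eigenvalues $\kappa_1,\kappa_2$. So $\delta_c=\kappa s+O(|s|^{1+\iota})$ for some $\iota>0$, where $\{\kappa,\bar\kappa\}=\{\kappa_1,\kappa_2\}$. The equation then gives $\dot\delta_c=\kappa+O(|s|^\iota)$ and $\ddot\delta_c=O(|s|^{\iota-1})$.

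Fix a small $s_0>0$ and put $\epsilon=m(-s_0)$.

**Lemma 3.5.** *If $\mathcal A=\emptyset$, then all derivatives of $\delta$ are bounded on $[-s_0,0]$, uniformly as $p\to0$.*

*Proof.* **Step 1: approach to the node.** Extend $\delta_c$ by $\kappa s$ for $s>0$, and let $\psi=\delta-\delta_c$. We claim that, for every fixed $R$,

$$
|\dot\psi|+\epsilon^{-1/2}|\psi|\to0\quad\text{uniformly on }[-2s_0,R\sqrt\epsilon].\tag{3.9}
$$

On this interval $a(\delta\dot\delta-B)=a\delta\dot\psi-a_1\psi+O(s_+^2)$, where $a_1$ is close to $a(0,0)\bar\kappa>0$. Put $\mathcal E=\dot\psi^2+a_1\psi^2/m$. While $\mathcal E\le1$,

$$
\dot{\mathcal E}\le\frac{C\delta_+}m\,\mathcal E+C_R(1+|\ddot\delta_c|)\sqrt{\mathcal E}.
$$

Also $|\psi|\le C\sqrt\epsilon$, so $\int\delta_+/m\le C_R$. At any fixed $s'<0$ we have $\mathcal E=O(\epsilon)$, locally uniformly in $s'$, by the proof of Lemma 3.4. Hence $\sqrt{\mathcal E}\le C_R\int_{s'}^0(1+|\ddot\delta_c|)+o(1)$. Letting $s'\to0$ proves (3.9).

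**Step 2: departure from the node.** We claim that, for some $R$,

$$
cs\le\delta\le Cs\qquad\text{on }[R\sqrt\epsilon,2s_0].\tag{3.10}
$$

By (3.1), $F<0$ at $s=-s_0$ and at $s=3s_0$. In between, $F$ could become positive only where $z\ge z_-$. After that $z$ would increase within $(z_-,z_+)$, where $S>0$, and $F$ could not return to 0. So $F\le0$ and $\dot\delta\le C$, which gives the upper bound.

Let $\eta$ be small, so that $\delta>\eta s$ at $2s_0$. Suppose the last point $s_2<2s_0$ with $\delta=\eta s$ has $s_2\ge R\sqrt\epsilon$. Then $\dot\delta(s_2)\ge0$, so $F(s_2)\ge-C$. On $[s_2,(1+\eta)s_2]$ we have $0<\delta\le C\eta s_2$ and $S(z)\ge cs_2$. By (2.2), $\dot F\ge cs_2/\epsilon$ there. So $F$ increases by $c\eta R^2$, contradicting $F\le0$ when $R$ is large.

**Step 3: a maximum principle.** Fix an integer $j>\max\{2,\bar\kappa/\kappa\}$, then a small $\eta$, then a small $\bar s\le s_0$. Let $s_1\le\bar s$ be maximal with $|\dot\delta-\kappa|\le\eta$ on $[-s_1,s_1]$. By (3.9), $s_1/\sqrt\epsilon\to\infty$.

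The function $w(s)=\delta(s_1s)/s_1$ solves (3.8) with coefficients

$$
a(s_1\cdot),\quad s_1^{-1}B(s_1\cdot),\quad s_1B_i(s_1\cdot),\quad s_1E(s_1\cdot),\tag{3.11}
$$

and with $\tilde m=m/s_1^2\to0$ in place of $m$. By (3.9), (3.10) and Lemma 2.1, all derivatives of $w$ are bounded at $s=\pm1$. Differentiating $j$ times gives, on $[-1,1]$,

$$
\tilde m\,w^{(j+2)}=A_jw^{(j+1)}+a\big[j\kappa-\bar\kappa+O(j\eta+js_1)+o(1)\big]w^{(j)}+R_j .
$$

Here $R_j$ is a sum of bounded multiples of products $\prod w^{(i_l)}$, with $2\le i_l<j$ and $\sum(i_l-1)\le j-1$.

Let $N=\|w^{(j)}\|_\infty$. Applying (2.1) to $\dot w-\kappa$ gives $|R_j|\le C+C\eta^{1/(j-1)}(1+N)$. At an interior maximum of $|w^{(j)}|$ we have $w^{(j+1)}=0$ and $w^{(j)}w^{(j+2)}\le0$. Hence $N\le C$. For larger $j$ the bracket is still positive and $R_j$ is bounded by induction. So $w$ is bounded in $C^\infty([-1,1])$.

Suppose $s_1\to0$ along a subsequence. A limit of $w$ is then smooth, equals $\kappa s$ for $s\le0$, and has $|\dot w(1)-\kappa|=\eta$. But $w-\kappa s$ solves $w\dot f=\bar\kappa f$ and vanishes to infinite order at 0, so it vanishes identically. This contradiction shows that $s_1\ge c$. On $[-s_0,-c]$ we use Lemma 3.2(b). ∎

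**Lemma 3.6.** *The set $\mathcal A$ is nonempty.*

*Proof.* Suppose it is empty, and keep the notation above. By Lemma 3.5, $\delta_c$ is smooth on $[-s_0,0]$, and $\psi\to0$ in $C^\infty([-s_0,0])$.

**Step 1: $\bar\kappa/\kappa$ is an integer.** Let $\mathcal Tf=\delta_c\dot f+(\dot\delta_c-B_\delta(s,\delta_c))f$. For smooth $f$ and $j>\bar\kappa/\kappa$,

$$
\|f\|_{C^j}\le C_j\big(\|\mathcal Tf\|_{C^j}+|f(-s_0)|\big).\tag{3.12}
$$

Indeed, smooth nonvanishing factors reduce $\mathcal T$ to $s\,d/ds-\bar\kappa/\kappa$. For this operator $f^{(j)}(s)=\int_0^1x^{j-1-\bar\kappa/\kappa}(\mathcal Tf)^{(j)}(xs)\,dx$, and the lower derivatives at $-s_0$ are given by the equation.

Equation (3.8) says that $\mathcal T\psi$ equals $m(\ddot\delta+B_1\dot\delta+B_0)/a$ plus terms quadratic in $(\psi,\dot\psi)$. The quadratic terms are $o(\|\psi\|_{C^j})$ in $C^j$. So (3.12) and (3.4) give $\psi=O(\epsilon)$ in $C^\infty$.

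Consequently $\mathcal T(\psi/\epsilon)=f_0+O(\epsilon)$ in $C^\infty$, with $f_0$ fixed. Along a subsequence $\psi/\epsilon\to\psi_1$, where $\mathcal T\psi_1=f_0$. By (3.4), the value of $\psi/\epsilon-\psi_1$ at $-s_0$ is comparable to $|\Delta|$, and $|\Delta|\gg\epsilon$. Using (3.12) again,

$$
\delta=\delta_c+\epsilon\psi_1+\epsilon\Delta\,(\psi_2+o(1))\quad\text{in }C^\infty,\qquad\mathcal T\psi_2=0,\quad\psi_2\not\equiv0 .\tag{3.13}
$$

Now $|\psi_2|\asymp|s|^{\bar\kappa/\kappa}$ and $\psi_2$ is smooth. Thus $n=\bar\kappa/\kappa$ is an integer, $n\ge2$, and $\psi_2^{(n)}(0)\ne0$.

**Step 2: a formal obstruction.** Let $d_j$ be the Taylor coefficients of $\delta$ at 0, and let $\epsilon_0=m(0)=c\epsilon+O(\epsilon^2)$. Then $d_0$ and $d_1-\kappa$ are $O(\epsilon_0)$. Compare Taylor coefficients in (3.8).

The equation of order 0 determines $d_0$, whose coefficient is $-\bar\kappa$. That of order 1 determines $d_1-\kappa$, whose coefficient is $\kappa-\bar\kappa$. That of order $j\ge2$ expresses $(j-n)\kappa d_j$ as a polynomial in $d_2,\dots,d_{j-1}$, plus terms containing a factor $\epsilon_0$, $d_0$ or $d_1-\kappa$.

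By induction on the power of $\epsilon_0$, the equations with $j\ne n$ give each $d_j$ an asymptotic expansion in powers of $\epsilon_0$, with coefficients polynomial in $d_n$. The equation of order $n$ then yields a formal series $\mathcal R=\sum_iR_i(d_n)\epsilon_0^i$, with polynomials $R_i$, such that

$$
\sum_{i\le N}R_i(d_n)\epsilon_0^i=O(\epsilon_0^{N+1})\qquad\text{for every }N.
$$

By (3.13), $d_n=e_0+e_1\epsilon_0+Y$, with constants $e_0,e_1$ and $|Y|\asymp(\epsilon_0|\log\epsilon_0|)^{2-\alpha}$. Distinct monomials $\epsilon_0^iY^l$ have distinct orders of magnitude. So the largest one occurring in $\mathcal R$ could not cancel, and $\mathcal R$ must be the zero series.

**Step 3: the obstruction is not zero.** Repeat the formal construction with the coefficients (3.11), now with $s_1$ as a free parameter. The resulting $R_i$ are polynomials in $s_1$. They vanish for $s_1>0$ by rescaling, and hence also for $s_1=0$.

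For $s_1=0$, the substitution $\delta=\kappa(s+f)$ gives

$$
\frac{\epsilon_0}{a(0,0)\kappa}\ddot f-s\dot f+nf=f\dot f .
$$

By homogeneity, the coefficient of each power of $d_n$ in the formal solution is a polynomial in $(s,\epsilon_0)$. We may therefore set $\epsilon_0=a(0,0)\kappa$. With $\mathcal H=\partial_s^2-s\partial_s+n$, we obtain polynomials $f_2,f_3$ such that

$$
\mathcal Hf_2=h_n\dot h_n=n\,h_nh_{n-1},\qquad\mathcal Hf_3=\tfrac d{ds}(h_nf_2).
$$

Here $h_j$ is the monic Hermite polynomial. Write $\mathbb E$ for the standard Gaussian mean. Then $\mathcal Hh_j=(n-j)h_j$, $\mathbb E(h_ih_j)=j!\,\delta_{ij}$, and

$$
\mathbb E(h_ih_jh_l)=\frac{i!\,j!\,l!}{(N-i)!\,(N-j)!\,(N-l)!}
$$

if $N=(i+j+l)/2$ is an integer not smaller than $i,j,l$. Otherwise this mean is zero.

If $n$ is odd, then $\mathbb E(h_n^2h_{n-1})>0$, so $f_2$ does not exist. If $n$ is even, the equation for $f_3$ requires $\mathbb E(h_{n+1}h_nf_2)=0$. Expanding $f_2$ in the $h_j$, only the indices $j=2i-1$ contribute, and the condition becomes

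$$
\sum_{i=1}^n\frac{\binom{2i-1}{i}}{(n+1-2i)\;i!\,(i-1)!\,(n-i)!\,(n+1-i)!}=0 .
$$

The denominator changes sign under $i\mapsto n+1-i$, and the numerator is strictly increasing in $i$. So the sum is negative, a contradiction. ∎

Fix the right endpoint $p^*$ of a component of $\mathcal A$. Its orbit never exits. From now on we consider only parameters $p\le p^*$ close to $p^*$. None of their orbits is trapped, so

$$
\text{no limit has a point with }\zeta\ge z_+\text{ on a subsonic arc or at its start.}\tag{3.14}
$$

Suppose $\gamma<6$, and put $F_0=(3\beta/2-2b+4z_-)/(\gamma+1)$. Then

$$
F_0+b-3z_->0,\qquad F_0<-\frac{S_z(z_-)}{\gamma+1},\qquad q(z,F_0)<0\ \text{ on }[z_-,z_+].\tag{3.15}
$$

The first two inequalities follow by substitution. For the third, $\Lambda=3\beta/2$ at $z_-$, and $\Lambda=3\beta/2-2|2-3\beta|\in(0,3\beta)$ at $z_+$. So $q<0$ at both points, by (2.7). In between, $q_{zz}=28-4z_+z_-(b+\gamma F_0)/z^3>0$, because $\gamma F_0\le-3/4$, $z_+\le5/12$ and $z_->1/4$.

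Fix a small $\eta>0$. For $p\in\mathcal A$, a **passage** is a time at which

$$
\zeta=z_--\eta,\qquad\Gamma\ge-\eta,\qquad\min F\le F_0,
$$

where the minimum is taken from that time to the exit.

**Lemma 3.7.** *Let $\gamma<6$. At every passage of sufficiently high level, $z<z_*$ and both inequalities in the definition are strict.*

*Proof.* Take a limit along passages with $M\to\infty$. By Lemma 3.2(c), $\Gamma(0)<0$. By Lemma 3.2(d), the arc before $\xi=0$ is subsonic. So $\xi=0$ is interior to a subsonic arc, and $z<z_*$.

Suppose $\Gamma(0)=-\eta$. Near $z_-$ we have $\zeta-z\asymp|\Gamma|^{1/2}$. The value $\zeta=z_-$ is reached in time $O(\eta)$, and afterwards $\Gamma'\ge c|\Gamma|^{1/2}$ by (2.6). So the arc ends after time $O(\sqrt\eta)$, with $z_-<\zeta<z_+$. By Lemma 3.2(c), this is the time $e$.

Along the arc, (3.1) gives $F\ge-S_z(z_-)/(\gamma+1)-O(\sqrt\eta)>F_0$. Near its end $z>z_-$ and $F>0$. From then on $F_n$ stays positive: by (2.2) while $z_n<z_+$, and by $F=M(\phi-k)$ when $z_n\ge z_+$. This contradicts the definition of a passage.

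Suppose next that $\min F_n=F_0$ for all $n$. If the limit had $F(0)=F_0$, then (3.1) and (3.15) would give $F'(0)<0$, which is impossible. So the minimum is interior. There $F'=0$ and $q(z,F_0)\ge0$.

By the first inequality of (3.15), $z\ge z_--O(\sqrt\eta)$ at this point. By the third, $z\ge z_++c$. Hence $\chi-1=S/(zF_0)\ge c$. Also $z<k\le\beta+o(1)$. So the orbit is trapped, a contradiction. ∎

**Lemma 3.8.** *On the orbit of $p^*$, $z\to\beta$ and $\zeta\to0$.*

*Proof.* **Step 1: double zeros of $z-z_*$.** Take $p_n<p^*$ and times with $z=z_*$, $z'=0$ and $M\to\infty$. At these times $F=3z_*-b<0$, so the limit has $k(0)=\phi(z_*,\zeta(0))$.

The case $\zeta(0)>z_*$ is excluded by Lemma 3.1, and $\zeta(0)=z_*$ by Lemma 3.2(c). So $z^\sharp(0)=z_*$, and the arc before $\xi=0$ is supersonic.

After $\xi=0$ we have $F_n'\le-cM_n$ as long as $z_n$ is near $z_*$. Thus $z_n$ drops by a fixed amount in time $o(1)$, $\min F_n\to-\infty$, and a subsonic arc follows. By (3.14), $\zeta(0)<z_+$. By Lemma 3.2(d), the limit has an earlier zero of $\Gamma$ with $\zeta=z_-$.

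For $\gamma\ge6$ this contradicts Lemma 3.3(b). For $\gamma<6$, integrating Lemma 3.2(c) backward from that zero gives $|\Gamma|\le C\eta^2$ at $\zeta=z_--\eta$. So the double zeros are preceded, within a bounded time, by passages.

**Step 2: counting.** If $\gamma\ge6$, let $\bar M(p)$ be the exit level.

If $\gamma<6$, consider high levels $M_1$ at which the orbit of $p^*$ has $\zeta\ne z_--\eta$. These are dense, by analyticity. By Lemma 3.7, for $p<p^*$ near $p^*$ the passages above $M_1$ are finite in number, vary continuously, and are neither created nor destroyed. Their number is thus a constant $n(M_1)$, which is nonincreasing in $M_1$. Fix $M_1$ with $n(M_1)$ minimal. Let $\bar M(p)$ be the level of the first passage above $M_1$, or the exit level if there is none.

In both cases $\bar M$ is continuous, and $z\ne z_*$ at level $\bar M(p)$. Moreover $\bar M(p)\to\infty$ as $p\uparrow p^*$, since the orbit of $p^*$ never exits and $n(M_1)$ is minimal.

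By Step 1, there is $M_2$ such that, for $p$ near $p^*$, all zeros of $z-z_*$ between levels $M_2$ and $\bar M(p)$ are simple. We may assume that $z\ne z_*$ at level $M_2$ on the orbit of $p^*$. The number of these zeros is then independent of $p$. Hence $z-z_*$ changes sign only finitely often on the orbit of $p^*$.

**Step 3: conclusion.** By (2.3), $\zeta$ is eventually monotone on this orbit. It is bounded, so it converges. Suppose it tends to a positive number. Then the arcs of any limit have $z\equiv z_*$ and $F<0$. By (3.1) they are subsonic, contradicting (3.14).

So $\zeta\to0$, and $z\ge z_*$ eventually. Every limit then has $z=k\in[z_*,\beta]$ and $k'=(\beta-k)(k+1-\beta)$ on all of $\mathbb R$. This forces $k\equiv\beta$. ∎

**Lemma 3.9.** *The orbit of $p^*$ defines a profile satisfying $z\ge c$ and (1.5).*

*Proof.* By Lemmas 3.8 and 3.2(b), $F\to\alpha$ and all derivatives of $F$ are bounded. So $P\to0$ and $M'/M\to1$. By (2.4),

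$$
z'=-(z-\beta)(z+1-\beta)+O(1/M).
$$

Hence $z-\beta=O(e^{-0.9\xi})$, and $M(z-\beta)^2$ is integrable. By (2.4) again,

$$
M(z-\beta)=F-P+(K-\beta M)
$$

is bounded, together with all its derivatives. Thus $z-\beta$, $F-\alpha$ and all their derivatives are $O(1/M)$. It follows that $M\asymp e^\xi\asymp r^{1/\beta}$. With $\varrho'=-F\varrho$, this gives (1.5). ∎

*Proof of Theorem 1.2.* Proposition 3.1 settles the case $\gamma\ne3$. For $\gamma=3$ we have $S\le0$. Any profile satisfies $F'=-(\gamma P-Mz)F+MS$, with $F\to0$ and $\gamma P-Mz\to\gamma P(0)>0$ as $\xi\to-\infty$. Hence $F\le0$ everywhere, and $\varrho$ is nondecreasing in $r$. ∎

## 4. Proof of Theorem 1.1

Fix a profile from Theorem 1.2. In this section constants do not depend on $T\le1$.

### The perturbation equations

Let $\rho_\infty=\tilde\rho$ if $\tilde\rho>0$, and $\rho_\infty=|x|^{-2}$ if $\tilde\rho=0$. Using a fixed radial cutoff, let $(\bar\rho,\bar u)$ equal $(\rho_s,u_s)$ for $|x|\le2$ and $(\rho_\infty,0)$ for $|x|\ge3$. Put $\bar D=\partial_t+\bar u\cdot\nabla$.

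We need a length scale adapted to the flow. Choose $r_1$ so that $z+rz_r\ge z_0/2$ on $[0,r_1]$. Define $\varphi(r)\asymp\langle r\rangle$ by

$$
\varphi(0)=1,\qquad r\varphi_r/\varphi=\chi_1(r)\big(1-Ar^{-1/\beta}\big),
$$

where the cutoff $\chi_1$ vanishes near 0 and equals 1 for $r\ge r_1$. Since $z\ge c$ and $|rz_r|\le Cr^{-1/\beta}$, a large constant $A$ gives

$$
z\,r\varphi_r/\varphi\le\min\{z,\,z+rz_r\}-c\langle r\rangle^{-1/\beta}.
$$

Let $d$ equal $\tau^\beta\varphi(|x|/\tau^\beta)$ for $|x|\le2$ and $\rho_\infty^{-1/2}$ for $|x|\ge3$. Put

$$
\omega=(\bar\rho d^2)^{-1},\qquad\bar c=\bar\rho^{(\gamma-1)/2}.
$$

Then $\omega\asymp d^{-1/\beta}$ for $|x|\le3$, and $\omega=1$ for $|x|\ge3$. By (1.5) and $\gamma>2$,

$$
|\bar u|\le C\bar c,\qquad\bar c\le C\min\{\omega d,\,d^{-1},\,\tau^{\beta-1}\},\qquad|\partial_t\log\bar\rho|+|\partial_t\log d|\le C\omega .
$$

The corresponding bounds hold after applying $d^i\nabla^i$. The matrix $\nabla\bar u$ is symmetric, and our choice of $\varphi$ gives

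$$
\bar D\log d-\lambda_{\min}(\nabla\bar u)\le-c\,\omega+C .\tag{4.1}
$$

Write $\rho=\bar\rho e^\theta$, $u=\bar u+\bar cv$ and $V=(\theta,v)$. With $\mathbb L=\mu\Delta+(\mu+\lambda)\nabla\operatorname{div}$, the first two equations of (1.1) become

$$
\begin{aligned}
\bar D\theta+\bar c\,v\cdot\nabla\theta+\bar c\operatorname{div}v&=\omega R_1+f_1,\\
\bar Dv+\gamma\bar c\,e^{(\gamma-1)\theta}\nabla\theta-e^{-\theta}\bar\rho^{-1}\mathbb Lv&=\omega R_2+f_2+f_H .
\end{aligned}\tag{4.2}
$$

Here $R_1$ is linear in $v$. The term $R_2$ is a smooth function of $(\theta,v,d\nabla v)$, affine in the last argument and vanishing at the origin. Their coefficients are bounded, together with all derivatives $d^i\nabla^i$. The cutoff errors $f_1,f_2$ vanish for $|x|\le2$. Finally, $f_H=(\rho\bar c)^{-1}(\nabla\times H)\times H$.

We use the norms

$$
\|V\|_j^2=\int\big(|V|^2+d^{2j}|\nabla^jV|^2\big)d^{-3}dx .
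$$

Cover $\mathbb R^3$, with bounded overlap, by balls of radius comparable to $d$, and rescale each to unit size. Then $\|\cdot\|_j^2$ is comparable to the sum of the squared $H^j$ norms, and each of our weights is comparable to a constant on each ball. So the usual embedding, product and interpolation inequalities hold uniformly, also with these weights inserted.

We have $\|(f_1,f_2)\|_j\le C_j$. Put $w=(\bar\rho\bar cd)^{1/2}\omega^{1/4}$ and $h=H/w$. For $j\ge4$ and $\|V\|_j\le1$,

$$
\|\omega^{-1/2}f_H\|_{j-1}\le C_j\|h\|_j^2 .\tag{4.3}
$$

For $\tilde\rho>0$, the classical local theory [20] applies in these norms. It gives unique solutions, continuous in the data, which stay smooth and can be continued while $\|V\|_j+\|h\|_j$ is bounded. For $\tilde\rho=0$ the same iteration applies, because $\bar\rho d^2=1$ at infinity makes the velocity equation uniformly parabolic on the rescaled balls.

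### Estimates

**Lemma 4.1.** *For every sufficiently large $j$, as long as $\|V\|_j$ is sufficiently small,*

$$
\frac d{dt}\|V\|_j^2\le C_j\int\omega|V|^2d^{-3}dx+C_j\big(1+\|h\|_j^4\big).\tag{4.4}
$$

*Proof.* Put

$$
\Theta=\int\omega d^{2j-3}|\nabla^j\theta|^2,\qquad\mathcal D=\int\omega d^{2j-1}|\nabla^{j+1}v|^2,
$$

$$
\mathcal I=\int\omega d^{-3}\Big(\sum_{i<j}|d^i\nabla^i\theta|^2+\sum_{i\le j}|d^i\nabla^iv|^2\Big).
$$

Apply $\nabla^j$ to (4.2), multiply by $d^{2j-3}\nabla^jV$, and integrate.

In the first equation, the transport term and its leading commutator contribute at most $(C-cj)\Theta+C_j\|V\|_j^2$, by (4.1). Since $\mu+\lambda>0$, the viscous term contributes $-c\mathcal D+C_j\mathcal I$. The two coupling terms contribute $C(\Theta\mathcal D)^{1/2}+C_j(\Theta\mathcal I)^{1/2}$, after one integration by parts in the pressure term. The constants $c$ and $C$ here do not depend on $j$.

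The other linear terms are bounded by $C_j(\Theta+\mathcal D+\mathcal I)^{1/2}\mathcal I^{1/2}$. After integrating $v\cdot\nabla|\nabla^j\theta|^2$ by parts, the nonlinear terms are bounded by $C_j\|V\|_j(\Theta+\mathcal D+\mathcal I)$. For $f_H$ we integrate by parts once and use (4.3).

Add the estimate of order zero, take $j$ large, and then take $\|V\|_j$ small. We obtain

$$
\frac d{dt}\|V\|_j^2+c(\Theta+\mathcal D)\le C_j\mathcal I+C_j\big(1+\|h\|_j^4\big).
$$

By interpolation, $\mathcal I\le\eta(\Theta+\mathcal D)+C_\eta\int\omega|V|^2d^{-3}$ for every $\eta>0$. ∎

**Lemma 4.2.** *Let $j\ge4$ and let $T$ be small. As long as $\|V\|_j\le1$, we have $\|H\|_{L^\infty}\le2\|H_0\|_{L^\infty}$ and $\|h\|_j\le C_j(H_0)$.*

*Proof.* We have $\|u\|_{L^\infty}\le C\tau^{\beta-1}$ and

$$
\int_0^t(t-t')^{-1/2}(T-t')^{\beta-1}dt'\le CT^{\beta-1/2}.
$$

Duhamel's formula for the heat equation therefore gives the first bound.

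Next perform the energy estimates of orders 0 and $j$ for $H$, with weights $w^{-2}d^{-3}$ and $w^{-2}d^{2j-3}$. The logarithmic time derivatives of these weights are $O(d^{-2})$. The field $d\,u$ is bounded in $H^j$ on each rescaled ball. Integrate the curl by parts, and absorb the intermediate derivatives into the diffusion. The resulting energy $\mathcal E\asymp\|h\|_j^2$ satisfies

$$
\frac{d\mathcal E}{dt}\le C\int|H|^2w^{-2}d^{-5}dx\le C\mathcal E+C\|H\|_{L^\infty}^2\tau^{1/2-2\beta},
$$

since $w^{-2}\asymp d^{1/(2\beta)}$ for $|x|\le3$. The last term is integrable because $\beta<3/4$. Also $\mathcal E(0)\le C(H_0)$. ∎

Now linearize (4.2) at $(\rho_s,u_s)$ on all of $\mathbb R^3$, without cutoff. In the variables $y=x/\tau^\beta$ and $s=\log(T/\tau)$ we obtain an autonomous system $\partial_sV=\mathcal LV$. Let $X^j$ be the Hilbert space with norm

$$
\|V\|_{X^j}^2=\int\big(|V|^2+\varphi^{2j}|\nabla_y^jV|^2\big)\varphi^{-3-1/\beta}dy .
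$$

**Lemma 4.3.** *For large $j$, $\mathcal L$ generates a strongly continuous semigroup on $X^j$. There are $a\in(0,1/4)$, a finite-rank projection $\Pi$ commuting with the semigroup, and an inner product on its range, such that*

$$
\|e^{s\mathcal L}(1-\Pi)\|\le Ce^{-2as},\qquad(\mathcal LV,V)\ge-\tfrac a2|V|^2\quad\text{for }V\in\operatorname{Ran}\Pi .
$$

*Proof.* Repeat the proof of Lemma 4.1 with the additional weight $d^{-1/\beta}$. There is no forcing, and (4.1) holds without the constant $C$. In the new variables the result is

$$
\frac d{ds}\|V\|_{X^j}^2\le-\|V\|_{X^j}^2+C\int|V|^2\varphi^{-3-2/\beta}dy .\tag{4.5}
$$

The semigroup is constructed from this estimate, by adding $\eta\varphi^2\Delta V$ to the system and letting $\eta\to0$.

The last integral in (4.5) is a compact quadratic form on $X^j$. So every weakly null sequence of unit vectors $V_n$ has $\limsup\|e^{\mathcal L}V_n\|_{X^j}\le e^{-1/2}$. Thus $e^{\mathcal L}$ has essential norm at most $e^{-1/2}$. Its spectrum outside the disc of that radius consists of isolated eigenvalues of finite multiplicity. Take for $\Pi$ the spectral projection of the eigenvalues of modulus at least 1. ∎

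### Conclusion

Fix a large $j$ and put $J=j+4$. Choose $V_1,\dots,V_N\in C_c^\infty$ whose projections form a basis of $\operatorname{Ran}\Pi$. Consider the data $H_0$ and

$$
V(x,0)=\sum_ic_iV_i(x/T^\beta),\qquad\Big|\sum_ic_i\Pi V_i\Big|\le\varepsilon .\tag{4.6}
$$

For small $T$, $V(\cdot,0)$ is supported in $|x|<1$, and $\|V(0)\|_J\le C\varepsilon$.

Let $W=\chi_2(x)V$, where the cutoff $\chi_2$ equals 1 for $|x|\le1$ and is supported in $|x|<2$. We regard $W$ as a function of $(y,s)$. Make the bootstrap assumptions

$$
|\Pi W|\le\varepsilon e^{-as},\qquad\|W\|_{X^j}\le C_*\varepsilon e^{-as},\qquad\|V\|_J\le\varepsilon^{1/2}.\tag{4.7}
$$

We choose $C_*$ large, then $\varepsilon$ small, and then $T$ small.

We have $\partial_sW=\mathcal LW+\mathcal N$. The terms of $\mathcal N$ caused by $\chi_2$ are supported in $1\le|x|\le2$ and are $O(\tau)$ in $X^j$. The magnetic term is $O(\tau^{1/2})$, by (4.3), Lemma 4.2 and $\tau\omega\le C$. The nonlinear terms carry the factor $\tau\omega\asymp\varphi^{-1/\beta}$, so they are bounded by

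$$
C\|W\|_{X^{j+2}}^2\le C\|W\|_{X^j}\|V\|_J .
$$

Hence $\|\mathcal N\|_{X^j}\le CC_*\varepsilon^{3/2}e^{-as}$.

Duhamel's formula and Lemma 4.3 give $\|W\|_{X^j}\le C(1+C_*\varepsilon^{1/2})\varepsilon e^{-as}$. This improves the second bound in (4.7). Next,

$$
\int\omega|V|^2d^{-3}dx\le C\tau^{-1}\|W\|_{X^j}^2+C .
$$

So Lemmas 4.1 and 4.2 give $\|V\|_J^2\le CC_*^2\varepsilon^2+C(H_0)T$, which improves the third bound.

Only the first bound in (4.7) can therefore fail. When it is an equality,

$$
\frac d{ds}\big(e^{2as}|\Pi W|^2\big)\ge a\varepsilon^2-CC_*\varepsilon^{5/2}>0 .
$$

Suppose it failed for all data (4.6). The time of failure would then depend continuously on the data. The value of $e^{as}\Pi W$ at that time would define a retraction of a closed ball onto its boundary, contradicting Brouwer's theorem.

So (4.7) holds on $[0,T)$ for some choice of the $c_i$. For this solution, $\rho\asymp\bar\rho$ everywhere, and $W\to0$ locally uniformly in $y$. This gives (1.4) and $\|\rho\|_{L^\infty}\asymp\tau^{-1/\gamma}$. Lemma 4.2 gives the bound on $H$. Theorem 1.1 is proved. ∎
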